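\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\epsilon}
\newcommand{\Dec}{\textup{Dec}}

\begin{document}

\title[Sharp decoupling for almost regular sets]{Sharp decoupling for almost regular sets on the moment curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

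\begin{abstract}
We bound the $\ell^2$ decoupling constant of an arbitrary collection of arcs on the moment curve in $\R^k$ in terms of its branching numbers. For $\alpha$-dimensional AD-regular collections with subpolynomial regularity constant, we deduce that the critical exponent is exactly $2\sum_{j=1}^k j\min(j,1/\alpha)$. On the parabola this is $\min(10,2+4/\alpha)$. The proof linearizes the entropy profile of a near extremizer, and then applies the planar Furstenberg set theorem $k-1$ times.
\end{abstract}

\maketitle

\section{Introduction}

We first recall the notion of regularity used by Demeter and Fu \cite{DF}.

\begin{definition}
Let $\alpha\in(0,1]$ and $C_{AD}\ge1$. A nonempty family $\I$ of disjoint intervals of length $\delta$ in $[-1,1]$ is \emph{$(\alpha,C_{AD})$-regular} if
$$C_{AD}^{-1}(|J|/\delta)^\alpha\le\#\{I\in\I:\;I\subset J\}\le C_{AD}(|J|/\delta)^\alpha$$
whenever the interval $J$ is centered in $\bigcup_{I\in\I}I$ and $2\delta\le|J|\le4$. We speak of \emph{almost regular} collections when $C_{AD}=\delta^{-o(1)}$ as $\delta\to0$.
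\end{definition}

Fix $k\ge2$, $2\le p<\infty$ and $C_0\ge2$. All constants may depend on these three numbers. Let $\Phi(x)=(x,x^2,\ldots,x^k)$. To an interval $I$ with left endpoint $c_I$ we attach the box
$$\theta_I=\Big\{\Phi(c_I)+\sum_{j=1}^kt_j\frac{\Phi^{(j)}(c_I)}{j!}:\;|t_j|\le C_0|I|^j\Big\}.$$
When $k=2$, it contains the vertical $|I|^2$-neighborhood of the arc above $I$. Let $\Dec_p(\I)$ be the least constant in the inequality
$$\Big\|\sum_{I\in\I}F_I\Big\|_{L^p(\R^k)}\le\Dec_p(\I)\Big(\sum_{I\in\I}\|F_I\|_{L^p(\R^k)}^2\Big)^{1/2},$$
for Schwartz functions $F_I$ with spectrum in $\theta_I$. By the theorems of Bourgain--Demeter \cite{BD} and Bourgain--Demeter--Guth \cite{BDG}, we have $\Dec_p(\I)\lesssim_\e\delta^{-\e}$ for $p\le k(k+1)$. We determine how far this range extends for almost regular collections. Put
\begin{equation}\label{gamma}
p_{k,\alpha}=2\sum_{j=1}^kj\min\Big(j,\frac1\alpha\Big),\qquad
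\gamma_p(\alpha)=\max\Big\{0,\;\frac\alpha2-\frac1p\sum_{j=1}^kj\min(j\alpha,1)\Big\}.
\end{equation}
For $\alpha>0$, we have $\gamma_p(\alpha)=0$ exactly when $p\le p_{k,\alpha}$. The function $\gamma_p$ is convex and nonnegative on $[0,1]$ and vanishes at $0$, so it is nondecreasing.

\begin{theorem}\label{main}
Let $\alpha\in(0,1]$ and $\e>0$.

(a) There is $C=C(\e)$ such that every $(\alpha,C_{AD})$-regular collection of $\delta$-intervals satisfies
$$\Dec_p(\I)\le(2C_{AD})^{C}\,\delta^{-\gamma_p(\alpha)-\e}.$$

(b) There is $B=B(\alpha,\e)$ such that, for arbitrarily small $\delta$, some $(\alpha,(\log\frac1\delta)^B)$-regular collection of $\delta$-intervals satisfies
$$\Dec_p(\I)\ge\delta^{-\gamma_p(\alpha)+\e}.$$
\end{theorem}

Thus $p_{k,\alpha}$ is the critical exponent for almost regular collections. It equals $k(k+1)$ at $\alpha=1$, and $k(k+1)(2k+1)/3$ for all $\alpha\le1/k$. On the parabola,
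$$p_{2,\alpha}=\min\Big(10,\;2+\frac4\alpha\Big).$$

For $k=2$, $p>6$ and $\alpha<1$, Demeter and Fu \cite{DF} obtained the bound $\delta^{-\e}(\#\I)^{\frac12-\frac3p-c_{p,\alpha}}$ with some $c_{p,\alpha}>0$. For example, when $p=8$ and $\alpha\le\frac12$, they lower the exponent of $\#\I$ from $\frac18$ to $\frac1{10}$. Theorem \ref{main} lowers it to $0$, and in general it gives
$$c_{p,\alpha}=\min\Big(\frac12-\frac3p,\;\frac{2(1-\alpha)}{p\alpha},\;\frac2p\Big).$$
They also conjectured square root cancellation at $p=2+\frac4\alpha$. For $\alpha\ge\frac12$, part (a) gives this, with polynomial dependence on $C_{AD}$. For $\alpha<\frac12$, part (b) shows that it cannot hold with such dependence. Nor can it hold with the dependence $C_{AD}^{(\log\log\frac1\delta)^{O(1)}}$ of the theorem in \cite{DF}. We do not address the case where $\alpha<\frac12$, $p>10$ and the dependence on $C_{AD}$ is unrestricted.

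Two recent sharp results on the parabola are related to ours. Altaf and Maldague \cite{AM} proved a square function estimate for directions of Assouad dimension $\alpha$, and Zhao and Zhao \cite{ZZ} proved the optimal Fourier moment bounds for Frostman measures. In both, the critical exponent is $\min(6,2+\frac2\alpha)$, so it lies in the range where decoupling already has no loss.

\medskip

Part (a) of Theorem \ref{main} is a special case of an estimate that needs no regularity.

\begin{definition}
Let $K\ge2$ be an integer. The intervals $[lK^{-i},(l+1)K^{-i})\subset[0,1)$, $l\in\Z$, are the \emph{$K$-adic intervals of generation $i$}. Let $\I$ consist of such intervals of generation $n$, and let $\alpha_1,\ldots,\alpha_n\in[0,1]$. We say that $\I$ has \emph{branching at most $(\alpha_1,\ldots,\alpha_n)$} if each interval of generation $i-1$ has at most $K^{\alpha_i}$ children that contain a member of $\I$.
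\end{definition}

\begin{theorem}[Decoupling for arbitrary collections]\label{tree}
For each $\e>0$ there is $C=C(\e)$ such that, for all $K\ge2$ and $n\ge1$, every collection with branching at most $(\alpha_1,\ldots,\alpha_n)$ satisfies
$$\Dec_p(\I)\le K^{C+\e n}\prod_{i=1}^nK^{\gamma_p(\alpha_i)}.$$
\end{theorem}

The case $\alpha_i\equiv1$ is the main theorem of \cite{BDG}, which we do not use. For $p\le k(k+1)(2k+1)/3$, Theorem \ref{tree} says that a power loss can only come from scales at which the collection has dimension larger than $1/k$. The product is the correct answer for all concave sequences, when $K$ is large compared with $n$.

\begin{theorem}[Sharpness]\label{sharp}
There is $C$ such that, for all $K\ge2$ and all concave sequences $\alpha_1,\ldots,\alpha_n\in[0,1]$, some collection with branching at most $(\alpha_1,\ldots,\alpha_n)$ satisfies
$$\Dec_p(\I)\ge K^{-C}(2n)^{-Cn}\prod_{i=1}^nK^{\gamma_p(\alpha_i)}.$$
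\end{theorem}

Here is the idea behind Theorem \ref{tree}. From a counterexample we extract a set of pairs $(z,I)$, where $z$ is a point at which $\sum F_I$ is large and $I$ is an interval that contributes at $z$. The sizes of this set with respect to boxes of all relevant shapes are recorded by a Lipschitz function $G$ of $k+1$ variables. Each mixed second derivative of $G$ has a sign. Because of this, repeated blow-ups make $G$ linear on a certain cone. Its slopes $\sigma_1,\ldots,\sigma_k$ are the codimensions of the set of points $z$ along the $k$ axes of a wave packet. Local $L^2$ orthogonality bounds $\sigma_1$ from below. The Furstenberg set theorem \cite{OS,RW} shows that $\sigma_{j+1}$ exceeds $\sigma_j$ by the dimension of the frequency set, until it reaches $1$. This produces the terms $\min(j\alpha,1)$ in \eqref{gamma}. No multilinear estimate is used.

Several ingredients come from earlier work. In \cite{DF}, $L^2$ orthogonality is used to show that parallel wave packets are sparse, and this is combined with the incidence bounds of \cite{DW,DO}. We follow that strategy. Our pigeonholing is a variant of the one in \cite{DF}, which is inspired by an argument of Guth. Lipschitz, submodular branching functions of several variables were used for point-line configurations by Cohen, Pohoata and Zakharov \cite{CPZ}. Entropies of chains of wave packets are combined with the Furstenberg set theorem in \cite{ZZ}, and differentiation at a typical scale appears in \cite{Par}. The main new step here is the linearization in Lemma \ref{linear}. It is what makes a planar incidence theorem sufficient in every dimension.

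Section \ref{sec:2} gives an application and the proof of Theorem \ref{sharp}. The function $G$ is constructed in Section \ref{sec:3}. Theorems \ref{tree} and \ref{main} are proved in Sections \ref{sec:4} and \ref{sec:5}.

\section{An application to integers with restricted digits}\label{sec:2}

For $A\subset\{0,\ldots,K^n-1\}$, let $\I_A$ consist of the intervals $K^{-n}[x,x+1)$ with $x\in A$. Write $e(t)=e^{2\pi it}$. Test decoupling with the functions $a_xe(z\cdot\Phi(K^{-n}x))\phi(z/L)$, where $\widehat\phi\in C_c^\infty$, and let $L\to\infty$. By periodicity,
\begin{equation}\label{transfer}
\Big\|\sum_{x\in A}a_xe(z\cdot\Phi(x))\Big\|_{L^p(\T^k)}\le\Dec_p(\I_A)\|a\|_{\ell^2}.
\end{equation}
Let $J_{s,k}(A)$ count the solutions in $A$ of the Vinogradov system
$$x_1^j+\ldots+x_s^j=x_{s+1}^j+\ldots+x_{2s}^j,\qquad1\le j\le k.$$

\begin{theorem}\label{vin}
Suppose that each base $K$ digit of the elements of $A$ takes at most $M\le K$ values once the more significant digits are specified. Then, with $C=C(s,k,\e)$,
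$$J_{s,k}(A)\le K^{C+\e n}(\#A)^s\max\Big\{1,\;M^s\prod_{j=1}^k\min(M^j,K)^{-j}\Big\}^n.$$
In particular, if $M^k\le K$, then $J_{s,k}(A)\le K^{C+\e n}(\#A)^s$ for all $s\le1^2+2^2+\ldots+k^2$.
\end{theorem}
\begin{proof}
Combine \eqref{transfer} with Theorem \ref{tree}, for $p=2s$ and $K^{\alpha_i}=M$.
\end{proof}

For unrestricted digits, the corresponding range is $s\le1+2+\ldots+k$. Biggs \cite{Bi} and Chang et al.\ \cite{Ch} go beyond that range when the digit set has little additive structure. Theorem \ref{vin} only involves the number of digits. We now show that consecutive digits are the worst case when $K$ is large.

\begin{proof}[Proof of Theorem \ref{sharp}]
We take $\I_A$, where
\begin{equation}\label{example}
A=\Big\{\sum_{i=1}^nd_iK^{n-i}:\;d_i\in\Z,\;0\le d_i<\lfloor K^{\alpha_i}\rfloor\Big\},
\end{equation}
and we bound the best constant in \eqref{transfer} from below. The indices with $\gamma_p(\alpha_i)>0$ are consecutive. If there are none, we use $\Dec_p\ge1$. Otherwise we set all other digits equal to zero. Multiplying all $x$ by a power of $K$ does not change the left side of \eqref{transfer}. So we may assume that $\gamma_p(\alpha_i)>0$ for every $i$.

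Let $\alpha(\cdot)$ be the piecewise linear extension of the sequence to $[1,n]$, and fix $j$. By concavity, for $x\in A$,
$$x^j=\sum_{l=j}^{jn}c_l(x)K^{jn-l},\qquad c_l(x)\in\Z,\quad0\le c_l(x)\le n^jK^{j\alpha(l/j)}.$$
The indices $l$ with $j\alpha(l/j)>1$ are consecutive. If there are $L\ge1$ of them, we merge their terms into a single multiple of a power of $K$, with coefficient at most $n^jK^{j+L}$. The function $\min(j\alpha(\cdot),1)$ has total variation at most $2$, so
$$\sum_{l=j}^{jn}\min(j\alpha(l/j),1)\le2j+j\sum_{i=1}^n\min(j\alpha_i,1).$$
Therefore all $x^j$ have the form $\sum_\iota m_\iota g_\iota$ with integers $0\le m_\iota\le L_\iota$. Here there are at most $kn$ fixed integers $g_\iota$, the bounds $L_\iota$ are at least $1$, and
$$\prod_\iota L_\iota\le K^C(2n)^{Cn}\prod_{i=1}^nK^{j\min(j\alpha_i,1)}.$$
By the pigeonhole principle, the Bohr set
$$E_j=\{t\in\T:\;\|tg_\iota\|\le(10k^2nL_\iota)^{-1}\text{ for all }\iota\}$$
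has measure at least $\prod_\iota(20k^2nL_\iota)^{-1}$. For $z\in E_1\times\ldots\times E_k$ and $x\in A$ we have $\|z\cdot\Phi(x)\|\le\frac1{10}$. Taking $a_x=1$ in \eqref{transfer} gives
$$\Dec_p(\I_A)\ge\frac12(\#A)^{1/2}\prod_{j=1}^k|E_j|^{1/p}.$$
Since $\#A\ge2^{-n}\prod_iK^{\alpha_i}$, the result follows.
\end{proof}

\section{Preliminaries for the proof of Theorem \ref{tree}}\label{sec:3}

We will deduce Theorem \ref{tree} from the following statement.

\begin{proposition}\label{core}
For each $\e>0$ there are $n$ and $K_0$ such that, for $K\ge K_0$, every collection with branching at most $(\alpha_1,\ldots,\alpha_n)$ satisfies
$\Dec_p(\I)\le K^{\e n+\sum_i\gamma_p(\alpha_i)}$.
\end{proposition}

Write $N=K^n$. In Sections \ref{sec:3.1} and \ref{sec:3.2}, implicit constants may depend on $n$, but not on $K$ or $\I$. The notation $X\lessapprox Y$ means $X\le C(\log K)^CY$ with $C=C(n)$.

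\subsection{The first estimate, via orthogonality}\label{sec:3.1}

For $z\in\R^k$ and $c\in\R$, let $z_j(c)=z\cdot\Phi^{(j)}(c)/j!$. The map $z\mapsto(z_1(c),\ldots,z_k(c))$ has determinant $1$, it is the identity for $c=0$, and
\begin{equation}\label{frame}
z_j(c')=\sum_{l=j}^k\binom lj(c'-c)^{l-j}z_l(c).
\end{equation}
The same Taylor expansion shows that
\begin{equation}\label{nest}
\theta_I\subset2^k\theta_J\quad\text{if }|I|\le|J|\text{ and }|c_I-c_J|\le|J|,
\end{equation}
where $2^k\theta_J$ is defined with $2^kC_0$ in place of $C_0$.

Let $\tau$ be a $K$-adic interval. The \emph{$\tau$-coordinates} of $z$ are $u_j=|\tau|^jz_j(c_\tau)$. A \emph{$\tau$-plank} is a cell of the standard tiling by translates of $[0,1)^k$ in these coordinates. A \emph{wide $\tau$-plank} is a cell of the standard tiling by translates of $[0,K)\times[0,1)^{k-1}$. Define
$$|z|_\tau=\max_j|u_j|,\qquad|z|_\tau^*=\max(K^{-1}|u_1|,|u_2|,\ldots,|u_k|).$$
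If $\tau'$ is a child of $\tau$, then \eqref{frame} gives
\begin{equation}\label{norms}
|z|_{\tau'}\lesssim|z|_\tau^*\le|z|_\tau.
\end{equation}
For $\tau$ of generation $i\le n$, put $E_i=2k(n+1-i)$ and consider the Peetre maximal function
$$\cM_\tau f(z)=\sup_{w\in\R^k}\frac{|f(z+w)|}{(1+|w|_\tau)^{E_i}}.$$
It is sublinear, and $\cM_\tau f(z)\sim\cM_\tau f(z')$ when $|z-z'|_\tau\lesssim1$. By \eqref{norms}, $\cM_\tau f\lesssim\cM_{\tau'}f$.

Given the functions $F_I$, write $F_\tau=\sum_{I\subset\tau}F_I$ and $A_\tau=\cM_\tau F_\tau$. For a set $S$ of children of $\tau$, write $F_S=\sum_{\tau'\in S}F_{\tau'}$.

\begin{lemma}\label{orth}
We have $\|A_\tau\|_p\lesssim\|F_\tau\|_p$. Moreover, if $\Omega$ is a wide $\tau$-plank with lower corner $z_\Omega$, then
$$\sum_{T\subset\Omega}\sup_T(\cM_\tau F_S)^2\lesssim K\sum_{\tau'\in S}A_{\tau'}(z_\Omega)^2,$$
where $T$ runs over the $K$ $\tau$-planks in $\Omega$.
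\end{lemma}
\begin{proof}
We work in $\tau$-coordinates, drop the subscript on the norms, and write $E=E_i$. If $f$ has spectrum in $2^k\theta_\tau$, then it is reproduced by convolution with a modulation of a fixed Schwartz function. H\"older's inequality and $1+|u|\le(1+|w|)(1+|u-w|)$ give
$$\cM_\tau f(z)^q\lesssim\int|f(z+u)|^q(1+|u|)^{-qE}du,\qquad q\in\{2,p\}.$$
By \eqref{nest}, this applies to $F_\tau$ and $F_S$. Integrating in $z$ proves the first claim.

For the second, translate so that $z_\Omega=0$. The left side is
$$\lesssim\int|F_S(u)|^2\sum_{l=0}^{K-1}(1+|u-le_1|)^{-2E}du\lesssim\int|F_S|^2\omega,\qquad\omega(u)=(1+|u|^*)^{2-2E}.$$
Fix a nonzero Schwartz function $\psi\ge0$ on $\R$ with spectrum in $[-1,1]$. Then $\omega$ is comparable to $\int\omega(u-Kye_1)\psi(y)dy$, whose spectrum in the variable $u_1$ lies in $[-1/K,1/K]$. In that variable, $F_{\tau'}$ has spectrum within $O(1/K)$ of $c_{\tau'}/|\tau|$, and these points are $1/K$-separated. Hence
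$$\int|F_S|^2\omega\lesssim\sum_{\tau'\in S}\int|F_{\tau'}|^2\omega.$$
By \eqref{norms}, $|F_{\tau'}(u)|\lesssim A_{\tau'}(0)(1+|u|^*)^{E-2k}$. Finally, $\int(1+|u|^*)^{2-4k}du\sim K$.
\end{proof}

\subsection{Pigeonholing}\label{sec:3.2}

For $W\subset\Z^k\times\I$ and a $K$-adic interval $\tau$, let
$$U_\tau=\{z:\;(z,I)\in W\text{ for some }I\subset\tau\}.$$

\begin{proposition}\label{pigeon}
Suppose that $\Dec_p(\I)>D\ge1$. There are a nonempty set $U\subset\Z^k$ with $\#U\le N^{k^2}$, a set $W\subset U\times\I$, and numbers $1\le r_i\le2K$, $1\le\mu_i\lessapprox r_i$ for $1\le i\le n$, with the following properties.

(a) We have $\#W\gtrapprox\#U\prod_ir_i$. For each $z$ and each $\tau$ of generation $i-1$, at most $r_i$ children $\tau'$ of $\tau$ satisfy $z\in U_{\tau'}$.

(b) If $\tau$ has generation $i-1$, then $U_\tau$ meets $\lessapprox K/\mu_i$ of the $\tau$-planks inside each wide $\tau$-plank.

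(c) If $V_I$ is the total volume of the $I$-planks that meet $U_I$, then
$$D\Big(\sum_{I\in\I}V_I^{2/p}\Big)^{1/2}\lessapprox(\#U)^{1/p}\prod_{i=1}^n(\mu_ir_i)^{1/2}.$$
\end{proposition}

Here $r_i$ is the number of children that contribute at a point, and $\mu_i$ measures their constructive interference.

\begin{proof}
\emph{Step 0. The set $U$.}
Choose $F=\sum F_I$ with $\|F\|_p>D(\sum\|F_I\|_p^2)^{1/2}$. Tile $\R^k$ by lattice cubes $Q$ of side $N^k$. Let $Q^*$ be an $O(1)$-dilate of $Q$ containing all $I$-planks that meet $Q$. By Minkowski's inequality and Lemma \ref{orth},
$$\sum_Q\Big(\sum_I\|A_I\|^2_{L^p(Q^*)}\Big)^{p/2}\lesssim\Big(\sum_I\|F_I\|_p^2\Big)^{p/2}.$$
So, after multiplying $F$ by a constant, some $Q$ satisfies
\begin{equation}\label{normal}
\sum_I\|A_I\|^2_{L^p(Q^*)}=1,\qquad\|F\|_{L^p(Q)}\gtrsim D.
\end{equation}
Since $A_I$ is essentially constant on $I$-planks, we have $A_I\lesssim1$ on $Q$. Thus $A_\tau\lesssim N$ on $Q$ for all $\tau$. Also $\sum_{z\in Q\cap\Z^k}A_{[0,1)}(z)^p\gtrsim D^p\ge1$. Dyadic pigeonholing gives $\lambda_0\gtrsim N^{-k^2}$ and $U\subset Q\cap\Z^k$ such that
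\begin{equation}\label{level}
A_{[0,1)}\sim\lambda_0\text{ on }U,\qquad D\lessapprox\lambda_0(\#U)^{1/p}.
\end{equation}

\emph{Step 1. A tree for each point.}
For a wide $\tau$-plank $\Omega$ and $\lambda\in2^\Z$, let $S(\tau,\Omega,\lambda)$ be the set of children $\tau'$ of $\tau$ with $\lambda/2<A_{\tau'}(z_\Omega)\le\lambda$. By \eqref{norms}, these children satisfy $A_{\tau'}\sim\lambda$ throughout $\Omega$.

Fix $z\in U$. We select intervals inductively, starting with $[0,1)$. Suppose that $\tau$, of generation less than $n$, has been selected. Let $\Omega$ be the wide $\tau$-plank containing $z$. For a small constant $c$, the classes with $\lambda\le cA_\tau(z)/K$ together contribute at most $A_\tau(z)/2$ to $\cM_\tau F_\tau(z)$. The other nonempty classes have $cA_\tau(z)/K<\lambda\lesssim N$. By induction $A_\tau(z)\gtrsim N^{-k^2-1}$, so there are $\lessapprox1$ such classes. We choose one of them, $S=S(\tau,\Omega,\lambda)$, with
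\begin{equation}\label{choice}
A_\tau(z)\lessapprox\cM_\tau F_S(z)\lesssim\lambda\,\#S,
\end{equation}
and we select all its members.

\emph{Step 2. The set $W$ and the parameters $r_i,\mu_i$.}
Each selected $I\in\I$ is reached through sets $S_1,\ldots,S_n$ with amplitudes $\lambda_1,\ldots,\lambda_n$. Let $r_i$ be the power of $2$ with $r_i/2<\#S_i\le r_i$. For each $z$, the sum of $\prod_i(\#S_i)^{-1}$ over the selected $I$ equals $1$. The sequence $(\lambda_i,r_i)_{i=1}^n$ takes $\lessapprox1$ values. Hence for one of them, the set $W$ of pairs $(z,I)$ with this sequence satisfies (a).

Put $\mu_i=\max\{1,\lambda_{i-1}^2/(r_i\lambda_i^2)\}$. By \eqref{choice}, $\lambda_{i-1}\lessapprox r_i\lambda_i$, so $\mu_i\lessapprox r_i$.

Let $\tau$ have generation $i-1$. All $z\in U_\tau\cap\Omega$ use the same set $S=S(\tau,\Omega,\lambda_i)$, and they satisfy $\cM_\tau F_S(z)\gtrapprox\lambda_{i-1}$. By Lemma \ref{orth}, they occupy $\lessapprox Kr_i\lambda_i^2/\lambda_{i-1}^2$ planks. They also occupy at most $K$ planks. This proves (b).

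Finally, \eqref{normal} gives $\lambda_n^2\sum_IV_I^{2/p}\lesssim1$. Together with \eqref{level} and $\lambda_0/\lambda_n\le\prod_i(\mu_ir_i)^{1/2}$, this proves (c).
\end{proof}

Properties (a)--(c) pass to any subset of $W$ of size $\gtrapprox\#W$. This lets us use the following standard lemma.

\begin{lemma}\label{unif}
Consider $L$ maps defined on a finite set $W$, and let $\kappa=(1+\log_2\#W)^{-L}$. There is $W'\subset W$ with $\#W'\ge\kappa\#W/2$ such that, for each map, the nonempty fibers in $W'$ have equal sizes up to a factor $4L/\kappa$.
\end{lemma}
\begin{proof}
There are numbers $s_1,\ldots,s_L$ and at least $\kappa\#W$ points whose $l$th fiber has size in $[s_l,2s_l)$ for every $l$. Keep only these points. They meet at most $\#W/s_l$ fibers of the $l$th map. Now repeatedly delete any fiber, of any map $l$, that has fewer than $\kappa s_l/(2L)$ points left. At most $\kappa\#W/2$ points are deleted in total.
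\end{proof}

\subsection{The entropy profile}\label{sec:3.3}

From now on, and until the end of its proof, assume that Proposition \ref{core} fails for some $\e>0$. Let $n\to\infty$ through powers of $2$. For each $n$ there are counterexamples with arbitrarily large $K$. We apply Proposition \ref{pigeon} to one of them, with
$$D=K^{\e n+\sum_i\gamma_p(\alpha_i)}.$$
Let $a\in[0,1]\cap\frac1n\Z$ and $b\in(\frac1n\Z)^k\cap[-n,n]^k$. For $(z,I)\in W$, let $X_a$ be the $K$-adic interval of length $N^{-a}$ containing $I$, let $c$ be its left endpoint, and put
$$Z_{a,b}=\big(X_a,\lfloor N^{-b_1}z_1(c)\rfloor,\ldots,\lfloor N^{-b_k}z_k(c)\rfloor\big).$$
We apply Lemma \ref{unif} to all the maps $(X_{a'},Z_{a,b})$ with $a'\ge a$, and call the new set $W$ again. All the losses so far are $\lessapprox1$. We choose $K=K(n)\ge2^n$ so large that each of them is at most $K^{1/n}=N^{1/n^2}$. From here on, implicit constants do not depend on $n$.

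Give $W$ the uniform probability measure, and let $\sH$ denote Shannon entropy with logarithms in base $N$. Define
$$G_n(a,b)=\sH(Z_{a,b})+b_1+\ldots+b_k.$$
We only consider $(a,b)$ in the cone
$$\cC=\{(a,b)\in\R\times\R^k:\;b_{j+1}\le b_j+a\text{ for }1\le j<k\}.$$
Write $\bv=(1,2,\ldots,k)$ and $\one=(1,\ldots,1)$. The points $(a,a\bv)$ correspond to planks, and the points $(a,a\bv+\frac1ne_1)$ correspond to wide planks.

If $(a,b)\in\cC$ and $|c-c'|\le N^{-a}$, then \eqref{frame} shows that
\begin{equation}\label{compare}
\max_jN^{-b_j}|w_j(c)|\sim\max_jN^{-b_j}|w_j(c')|,\qquad w\in\R^k.
\end{equation}
Therefore, for $(a,b)\in\cC$ and $a'\ge a$,
\begin{equation}\label{equiv}
Z_{a',b}\text{ and }(X_{a'},Z_{a,b})\text{ determine each other up to }O(1)\text{ choices.}
\end{equation}
This gives the first of the identities
\begin{align}
G_n(a',b)-G_n(a,b)&=\sH(X_{a'}\mid Z_{a,b})+O(n^{-2}),\label{inca}\\
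G_n(a,b+se_j)-G_n(a,b)&=s-\sH(Z_{a,b}\mid Z_{a,b+se_j}),\qquad s\ge0.\label{incb}
\end{align}
The second holds for all $b$, because the grids are nested. The two conditional entropies lie in $[0,a'-a]$ and $[0,s]$, respectively. So the $G_n$ are uniformly Lipschitz on the lattice points of $\cC$, up to errors $O(n^{-2})$. They are also locally bounded.

Along a subsequence, the $G_n$ converge locally uniformly to a Lipschitz function $G$ on $\cC\cap\{0\le a\le1\}$. We may also assume that, uniformly in $a$,
$$\sH(X_a)\to\int_0^a\beta,\qquad\sum_{i\le na}\log_Nr_i\to\int_0^a\nu,\qquad\sum_{i\le na}\log_N\mu_i\to\int_0^am,$$
and $\frac1n\sum_{i\le na}\gamma_p(\alpha_i)\to\int_0^a\bar\gamma$. Here $\beta,\nu,m,\bar\gamma$ are bounded measurable functions on $[0,1]$. Finally, let
$$g(a)=\frac d{da}G(a,a\bv).$$

\begin{lemma}\label{profile}
We have $0\le m\le\nu\le\beta\le1$ almost everywhere. The following hold for $a\le a'$, $s\ge0$ and $b\le b'$ (coordinatewise), provided all the points lie in the domain of $G$.
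\begin{enumerate}
\item[(G1)] $0\le G(a,b+se_j)-G(a,b)\le s$, and $\int_a^{a'}\nu\le G(a',b)-G(a,b)\le\int_a^{a'}\beta$.
\item[(G2)] $G(a',b)-G(a,b)\le G(a',b')-G(a,b')$.
\item[(G3)] If $b_j=b_j'$, then $G(a,b+se_j)-G(a,b)\ge G(a,b'+se_j)-G(a,b')$.
\item[(G4)] $G(a+s,a\bv+se_1)-G(a+s,a\bv)\ge\int_a^{a+s}m$.
\end{enumerate}
Moreover,
\begin{equation}\label{budget}
\e+\int_0^1\gamma_p(\beta)\le\int_0^1\Big(\frac{m+\nu-\beta}2-\frac{g-\beta}p\Big).
\end{equation}
\end{lemma}
\begin{proof}
By continuity, it suffices to consider dyadic rational parameters. The chain rule gives
$$\log_N\#W=\sH(z)+\sum_{i=1}^n\sH(X_{i/n}\mid X_{(i-1)/n},z).$$
By Proposition \ref{pigeon}(a), the terms on the right are at most $\log_N\#U$ and $\log_Nr_i$, respectively, and the deficits add up to $o(1)$. Hence
\begin{equation}\label{sat}
\sH(z)=\log_N\#U+o(1),\qquad\sH(X_{a'}\mid X_a,z)\to\int_a^{a'}\nu.
\end{equation}
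The variable $Z_{a,b}$ determines $X_a$ and is determined by $(X_a,z)$. So the entropy in \eqref{inca} lies between $\sH(X_{a'}\mid X_a,z)$ and $\sH(X_{a'}\mid X_a)\le a'-a$. Together with \eqref{incb}, this proves (G1) and $\nu\le\beta\le1$. Since $1\le\mu_i\le K^{1/n}r_i$, we also have $0\le m\le\nu$.

Increasing $b$ to $b'$ makes the conditioning in \eqref{inca} coarser, which proves (G2). The entropy in \eqref{incb} is that of $\lfloor N^{-b_j}z_j(c)\rfloor$ given $Z_{a,b+se_j}$, so the same reasoning proves (G3).

For (G4), let $t=(i-1)/n\in[a,a+s)$ and $b^t=(t,2a,\ldots,ka)$. Then
\begin{align*}
\sH(Z_{a+s,b^t}\mid Z_{a+s,b^t+e_1/n})&\le\sH(Z_{a+s,t\bv}\mid Z_{a+s,t\bv+e_1/n})\\
&\le\sH(Z_{t,t\bv}\mid Z_{t,t\bv+e_1/n})+O(n^{-2})\\
&\le\tfrac1n-\log_N\mu_i+O(n^{-2}).
\end{align*}
The first step coarsens the conditioning, the second uses \eqref{equiv}, and the third is Proposition \ref{pigeon}(b). Now use \eqref{incb} and sum over $t$.

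It remains to prove \eqref{budget}. By Jensen's inequality,
\begin{align*}
\log_N\sum_IV_I^{2/p}&\ge\sH(X_1)+\frac2p\,\mathbb E\log_NV_I\\
&\ge\sH(X_1)+\frac2p\big(G_n(1,\bv)-\sH(X_1)\big).
\end{align*}
We insert this into Proposition \ref{pigeon}(c), and use \eqref{sat} and $\sH(z)=G_n(0,0)$. In the limit we obtain \eqref{budget} with $\bar\gamma$ in place of $\gamma_p(\beta)$. Next, $\sH(X_{i/n}\mid X_{(i-1)/n})\le\alpha_i/n$, and $\gamma_p$ is convex and nondecreasing. So for all $a<a'$,
$$\gamma_p\Big(\frac1{a'-a}\int_a^{a'}\beta\Big)\le\frac1{a'-a}\int_a^{a'}\bar\gamma.$$
Thus $\gamma_p(\beta)\le\bar\gamma$ almost everywhere.
\end{proof}

\subsection{The second estimate, via Furstenberg sets}

Let $|E|_\Delta$ denote the $\Delta$-covering number of $E$. A nonempty bounded set $E$ is a \emph{$(\Delta,s,C)$-set} if $|E\cap B(x,\rho)|_\Delta\le C\rho^s|E|_\Delta$ for all $x$ and all $\rho\ge\Delta$. The next theorem is our only substantial external input.

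\begin{theorem}[Ren--Wang {\cite[Theorem 4.1]{RW}}]\label{fur}
Let $s\in(0,1]$, $t\in(0,2]$ and $\eta>0$. There is $\kappa>0$ such that the following holds for all small enough $\Delta$. Let $\cP\subset[0,1]^2$ be a $(\Delta,t,\Delta^{-\kappa})$-set. For each $q\in\cP$, let $S_q\subset[0,1]$ be a $(\Delta,s,\Delta^{-\kappa})$-set. Then
$$\big|\{(\xi,q_1+\xi q_2):\;q\in\cP,\;\xi\in S_q\}\big|_\Delta\ge\Delta^{-s-\min(t,\frac{s+t}2,1)+\eta}.$$
\end{theorem}

The pair $(\xi,q_1+\xi q_2)$ parametrizes a line through $q$, so the left side counts $\Delta$-tubes. The case of almost regular $\cP$, which is the one that arises below, is due to Orponen and Shmerkin \cite{OS}.

The cone $\cC$ is invariant under dilations and under translations by multiples of $(1,\bv)$. For a function $f$ on a subset of $\cC$, define its \emph{rescalings} by
$$f^{a_1,r}(a,b)=\frac{f(a_1+ra,\;a_1\bv+rb)-f(a_1,a_1\bv)}r,\qquad r>0.$$
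A \emph{tangent at $a_0\in(0,1)$} is a locally uniform limit on $\cC$ of functions $G^{a_1,r}$, along a sequence with $a_1\to a_0$ and $r\to0$. Rescalings of tangents at $a_0$ are tangents at $a_0$. By a diagonal argument, so are their locally uniform limits.

We will look at tangents on the subcone
$$\cK=\{(a,b):\;b_1-a\ge b_2-2a\ge\ldots\ge b_k-ka\ge0\}\subset\cC.$$

\begin{proposition}\label{growth}
Suppose that a tangent equals $\nu_*a+\sum_l\sigma_lb_l$ on $\cK$. Let $1\le j<k$. If $\nu_*>0$ and $\sigma_j>0$, then
$$\sigma_{j+1}\ge\min(\sigma_j+\nu_*,1).$$
\end{proposition}
\begin{proof}
By (G1), all the slopes lie in $[0,1]$. We may assume that $\sigma_{j+1}<1$. Put $t=2-\sigma_j-\sigma_{j+1}\in(0,2)$. Fix $\eta>0$, and let $\kappa\le\eta$ be given by Theorem \ref{fur} with $s=\nu_*$.

Choose dyadic rationals $a,r$ with $0<a<a+r<1$ such that $G^{a,r}$ is within $\kappa/10$ of the given linear function on $\cK\cap[0,k+1]^{k+1}$. Let
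$$b=a\bv+r(\underbrace{k+1,\ldots,k+1}_{j+1},k,\ldots,k),\qquad b(\rho)=b-\rho(e_j+e_{j+1}).$$
This choice ensures that
\begin{equation}\label{facet}
b_{j+1}-a=b_j,\qquad b_l-(l-j)a=b_j-r\quad\text{for }l\ge j+2.
\end{equation}
For $0\le\rho,\rho'\le r$, the points $(a+\rho',b(\rho))$ and $(a+r,b-re_j)$ correspond under the rescaling to points of $\cK\cap[0,k+1]^{k+1}$. Write $h(a,b)=G(a,b)-\sum_lb_l$. Then
\begin{align}
h(a,b(\rho))-h(a,b)&\ge t\rho-\kappa r/5,\label{pts}\\
h(a+\rho,b(r))-h(a,b(r))&\ge\nu_*\rho-\kappa r/5,\label{dirs}\\
h(a+r,b-re_j)-h(a,b)&\le(\nu_*+1-\sigma_j+\kappa/5)r.\label{tubes}
\end{align}

Now let $n$ be large, and put $\Delta=N^{-r}$. By Lemma \ref{unif} and \eqref{equiv}, for $(a',b')\in\cC$ and $a''\ge a'$,
\begin{equation}\label{fibers}
\text{each nonempty fiber of }(X_{a''},Z_{a',b'})\text{ has size }N^{-h(a'',b')+o(1)}\#W,
\end{equation}
uniformly for bounded $b'$.

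Fix a nonempty fiber $W_0$ of $Z_{a,b}$. On $W_0$ the interval $X_a$ is fixed; call its left endpoint $c$. There is a point $z^0$ such that, for each $(z,I)\in W_0$, the numbers $u_l=N^{-b_l}(z-z^0)_l(c)$ lie in $[0,1)$. To $(z,I)\in W_0$ we attach a point $q$ and a slope $\xi$. The point $q$ is $(u_j,u_{j+1})$ rounded down to $\Delta\Z^2$. The slope $\xi\in[0,1)\cap\Delta\Z$ is defined by writing the left endpoint of $X_{a+r}$ as $c'=c+\xi N^{-a}$. Let $\cP$ be the set of points $q$ that occur, and let $S_q$ be the set of slopes that occur together with $q$.

The points of $\cP$ correspond to the values of $Z_{a,b(r)}$ on $W_0$. The occupied grid squares of side $N^{-\rho}$, for $\rho\in[0,r]\cap\frac1n\Z$, correspond to the values of $Z_{a,b(\rho)}$. By \eqref{pts} and \eqref{fibers}, such a square contains a fraction at most $N^{-t\rho}\Delta^{-\kappa/4}$ of $\cP$. Passing to intermediate radii costs $O(K^2)=N^{o(1)}$. So $\cP$ is a $(\Delta,t,\Delta^{-\kappa/2})$-set. In the same way, \eqref{dirs} and \eqref{fibers}, applied to $(X_{a+\rho},Z_{a,b(r)})$, show that each $S_q$ is a $(\Delta,\nu_*,\Delta^{-\kappa/2})$-set.

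By \eqref{frame} and \eqref{facet},
$$N^{-b_j}(z-z^0)_j(c')=q_1+(j+1)\xi q_2+O(\Delta).$$
Thus, on $W_0$, the value of $Z_{a+r,b-re_j}$ determines $(\xi,q_1+(j+1)\xi q_2)$ up to $O(\Delta)$. By \eqref{compare}, the fibers of $Z_{a+r,b-re_j}$ that meet $W_0$ are all contained in a union of $O(1)$ fibers of $Z_{a,b}$. By \eqref{tubes} and \eqref{fibers}, their number is at most $\Delta^{-(\nu_*+1-\sigma_j+\kappa/4)}$.

We apply Theorem \ref{fur} to the points $(q_1/(j+1),q_2)$, and let $n\to\infty$ and then $\eta\to0$. This gives
$$1-\sigma_j\ge\min\Big(t,\frac{\nu_*+t}2,1\Big).$$
The left side is smaller than $1$ because $\sigma_j>0$. It is smaller than $t$ because $\sigma_{j+1}<1$. Hence $2-2\sigma_j\ge\nu_*+t$, which means $\sigma_{j+1}\ge\sigma_j+\nu_*$.
\end{proof}

\section{Proof of Theorem \ref{tree}}\label{sec:4}

We keep the assumption and the notation of Section \ref{sec:3.3}. By Lemma \ref{profile}, there is a common Lebesgue point $a_0\in(0,1)$ of $\beta,\nu,m,g$ at which
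\begin{equation}\label{bad}
0\le m\le\nu\le\beta\le1,\qquad\frac{m+\nu-\beta}2-\frac{g-\beta}p>\gamma_p(\beta).
\end{equation}
From now on $\beta,\nu,m,g$ denote the values at $a_0$.

Let $\cT$ be the set of tangents $f$ at $a_0$ that satisfy (G1)--(G4) on all of $\cC$ with these constant values, and also satisfy $f(a,a\bv)=ga$. The functions $G^{a_0,r}$ have subsequential limits as $r\to0$, and these limits belong to $\cT$. The set $\cT$ is closed under rescalings. Its members are uniformly Lipschitz, and it is compact for locally uniform convergence.

The line $\{(a,a\bv)\}$ has measure zero, so Rademacher's theorem says nothing about tangents. We use monotonicity instead.

\begin{lemma}[Linearization]\label{linear}
Some $f\in\cT$ is linear on $\cK$.
\end{lemma}
\begin{proof}
Use the coordinates $y_j=b_j/j$ for $j\le k$, and $y_{k+1}=a$. The rescalings now come from the maps $y\mapsto s_0\one+ry$. Let $\cK_1=\R$, and for $2\le l\le k+1$ let
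$$\cK_l=\{(y_1,\ldots,y_l):\;y_1-y_l\ge2(y_2-y_l)\ge\ldots\ge(l-1)(y_{l-1}-y_l)\ge0\}.$$
These are convex cones with nonempty interior, and $\cK_{k+1}=\cK$. Raising $y_l$ to $y_{l-1}$ preserves the inequalities. Therefore $\cK_{l-1}$ is the projection of $\cK_l$ to the first $l-1$ coordinates.

We prove by descending induction on $l$ that some $f\in\cT$ has the form
\begin{equation}\label{form}
f(y)=f_l(y_1,\ldots,y_l)+(\text{a linear function of }y_{l+1},\ldots,y_{k+1})\quad\text{on }\cK.
\end{equation}
This is trivial for $l=k+1$. The case $l=0$ is the lemma, since $f(0)=0$. Assume \eqref{form} for some $l\ge1$, and write points of $\cK_l$ as $(y',s)$ with $y'\in\R^{l-1}$.

Let $(y',s)$ and $(y'',s)$ be interior points of $\cK_l$ with $y'\le y''$, and let $\rho>0$ be small. Consider the increment
$$f_l(y',s+\rho)-f_l(y',s).$$
If $l=k+1$, then by (G2) it does not decrease when $y'$ is replaced by $y''$. If $l\le k$, it equals
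$$f(y',s+\rho,s,\ldots,s)-f(y',s,s,\ldots,s),$$
because both of these points lie in $\cK$. By (G3), it then does not increase when $y'$ is replaced by $y''$. We fix the sign $\pm$ so that the increment of $\pm f_l$ is nonincreasing in $y'$.

For $s$ outside a null set, the derivative $\phi_{y'}(s)=\pm\partial_sf_l(y',s)$ exists for all rational $y'$ such that $(y',s)$ is interior to $\cK_l$. It is nonincreasing in $y'$. With $y'$ ranging over these points, and for integers $q\ge1$, define the bounded measurable functions
$$\phi(s)=\sup_{y'}\phi_{y'}(s),\qquad\psi_q(s)=\inf_{|y'-s\one|<1/q}\phi_{y'}(s).$$
(For $l=1$, both are $\pm f_1'(s)$.) If $(y'',s)$ is interior, then all coordinates of $y''$ exceed $s$. So $y'\le y''$ for every $y'$ close enough to $s\one$. It follows that $\psi_q(s)$ increases to $\phi(s)$ as $q\to\infty$.

Choose $s_0$ outside the null set to be a Lebesgue point of $\phi$ and of every $\psi_q$. Let $\tilde f\in\cT$ be a subsequential limit of $f^{s_0,r}$ as $r\to0$. It also has the form \eqref{form}. Take interior points $(y',s_1)$ and $(y',s_2)$ of $\cK_l$ with $s_1<s_2$, and fix $q$. For small $r$, the quantity
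$$\pm\frac{f_l(s_0\one+ry',s_0+rs_2)-f_l(s_0\one+ry',s_0+rs_1)}{r(s_2-s_1)}$$
lies between the averages of $\psi_q$ and of $\phi$ over $[s_0+rs_1,s_0+rs_2]$. To see this, approximate $s_0\one+ry'$ by rational points and integrate in $s$. Letting $r\to0$ and then $q\to\infty$, we find that
$$\tilde f_l(y',s_2)-\tilde f_l(y',s_1)=\pm\phi(s_0)(s_2-s_1).$$
By continuity and the convexity of $\cK_l$, this holds on all of $\cK_l$. Hence $\tilde f$ satisfies \eqref{form} with $l-1$ in place of $l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Let $f\in\cT$ be equal to $\nu_*a+\sum_j\sigma_jb_j$ on $\cK$. By (G1), and since $(1,\bv)\in\cK$,
\begin{equation}\label{slopes}
\nu\le\nu_*\le\beta,\qquad0\le\sigma_j\le1,\qquad g=\nu_*+\sum_{j=1}^kj\sigma_j.
\end{equation}
By (G1) and (G4), we have $f(1,0)\ge\nu$ and $f(1,e_1)-f(1,0)\ge m$. The points $(0,e_1)$, $(0,k\one)$ and $(1,k\one)$ lie in $\cK$. So (G2) gives
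$$m+\nu\le f(1,e_1)\le f(0,e_1)+f(1,k\one)-f(0,k\one)=\sigma_1+\nu_*.$$
Put $w=m+\nu-\beta$. The last inequality and \eqref{slopes} imply
\begin{equation}\label{w}
\sigma_1\ge w,\qquad g-\beta\ge w+\sum_{j=2}^kj\sigma_j.
\end{equation}

If $w\le0$, then $\frac w2-\frac{g-\beta}p\le(\frac12-\frac1p)w\le0$. This contradicts \eqref{bad}.

Suppose that $w>0$. We have $w\le m\le\nu\le\nu_*\le\beta\le1$. Starting from $\sigma_1\ge w$, we apply Proposition \ref{growth} for $j=1,\ldots,k-1$, and get $\sigma_j\ge\min(jw,1)$ for every $j$. By \eqref{w},
$$\frac w2-\frac{g-\beta}p\le\frac w2-\frac1p\sum_{j=1}^kj\min(jw,1)\le\gamma_p(w)\le\gamma_p(\beta).$$
This again contradicts \eqref{bad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tree}]
Let $n_0$ and $K_0\ge2$ be given by Proposition \ref{core}, with $2^kC_0$ in place of $C_0$. Given $K$ and $n$, put $q=\lfloor n/n_0\rfloor$. If $K^q<K_0$, then Cauchy--Schwarz gives $\Dec_p(\I)\le K^{n/2}\le(KK_0)^{n_0/2}\le K^C$.

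Otherwise, group the first $qn_0$ generations into $n_0$ blocks of length $q$. Let $\alpha_l'$ be the average of the $\alpha_i$ over block $l$. In base $K^q$, the ancestors $\tau$ of length $K^{-qn_0}$ of the members of $\I$ have branching at most $(\alpha_1',\ldots,\alpha'_{n_0})$. By \eqref{nest}, Proposition \ref{core} applies to the functions $F_\tau$. By convexity, $q\sum_l\gamma_p(\alpha_l')\le\sum_i\gamma_p(\alpha_i)$. Passing from the $F_\tau$ to the $F_I$ by Cauchy--Schwarz costs at most $K^{n_0/2}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:5}

We begin with (a). Translations of $x$ act on $\R^k$ by affine maps that preserve the curve and the family of boxes $\theta_I$. After splitting $\I$ into two parts and translating one of them, it suffices to treat the intervals with midpoints in $[0,1)$.

Let $C$ be as in Theorem \ref{tree}, and take $n=\lceil C/\e\rceil$ and $K=\lfloor\delta^{-1/n}\rfloor$. We may assume that $K\ge2$, since otherwise $\#\I\lesssim_\e1$. Then $\delta\le K^{-n}\le2^n\delta$. Group the intervals according to the $K$-adic interval of generation $n$ that contains their midpoint, and let $\I'$ be the resulting $K$-adic collection. Each group has $O_\e(1)$ members. By \eqref{nest}, it suffices to bound $\Dec_p(\I')$, with $2^kC_0$ in place of $C_0$.

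Suppose that a $K$-adic interval of length $K\rho$ has $M$ occupied children, and choose one midpoint $x$ in each. Each interval $[x-\rho,x+\rho]$ contains at least $C_{AD}^{-1}(2\rho/\delta)^\alpha$ members of the original collection. These $M$ intervals overlap at most three times. They lie in an interval of length $4K\rho\le4$ centered at one of the midpoints, and that interval contains at most $C_{AD}(4K\rho/\delta)^\alpha$ members. Therefore $M\le6C_{AD}^2K^\alpha$.

We may thus take $K^{\alpha_i}=\min(K,6C_{AD}^2K^\alpha)$. Since $\gamma_p(\alpha_i)\le\gamma_p(\alpha)+\frac12(\alpha_i-\alpha)$, Theorem \ref{tree} gives
$$\Dec_p(\I')\le K^{2\e n}\big(3C_{AD}K^{\gamma_p(\alpha)}\big)^n\le(3C_{AD})^n\delta^{-\gamma_p(\alpha)-2\e}.$$
This proves (a), after renaming $\e$.

\medskip

For (b), let $B\ge1/\alpha$ be a large integer, and let $K=n^B$ and $\delta=K^{-n}$. Take the collection $\I_A$ from \eqref{example}, with $\alpha_i\equiv\alpha$. The proof of Theorem \ref{sharp} gives
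$$\Dec_p(\I_A)\ge K^{-C}(2n)^{-Cn}\delta^{-\gamma_p(\alpha)}\ge\delta^{-\gamma_p(\alpha)+\e},$$
provided $B$ and $n$ are large in terms of $\e$.

It remains to check regularity. Let $M=\lfloor K^\alpha\rfloor$. Since $K^\alpha\ge n\ge2$, we have $M^l\sim K^{\alpha l}$ for $0\le l\le n$, with absolute constants. Let $J$ be centered in the union of the intervals, with $2\delta\le|J|\le4$. Choose $0\le i\le n$ with $2K^{-i}\le|J|\le2K^{1-i}$. Then $J$ contains an occupied interval of generation $i$, and meets $O(K)$ of them. Each contains $M^{n-i}\sim(K^{-i}/\delta)^\alpha$ members of $\I_A$. So $\I_A$ is $(\alpha,O(K))$-regular. As $\log\frac1\delta=Bn\log n$, this constant is at most $(\log\frac1\delta)^B$ for large $n$. \qed

\begin{remark}
Theorem \ref{tree} and Theorem \ref{main}(a) hold for any $C^{k+1}$ curve whose first $k$ derivatives are everywhere linearly independent, for instance a circular arc. This follows by the usual approximation argument, as in \cite[Section 7]{BD}. On an interval $J$, the curve is within $O(|J|^{k+1})$ of its Taylor polynomial of degree $k$, which is an affine image of $\Phi$. After rescaling, Theorem \ref{tree} therefore takes us from generation $i$ to any generation up to $i(k+1)/k$. We reach generation $\max(2k,\lceil\e n\rceil)$ by Cauchy--Schwarz. After that, $O_\e(1)$ such steps suffice.
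\end{remark}

\begin{remark}
To recover only the theorem of \cite{BDG}, it is enough to know that $\sigma_{j+1}\ge\sigma_j$ in Proposition \ref{growth}. This requires Theorem \ref{fur} only with $t/2$ in place of the minimum. The sharp Furstenberg estimate accounts for the whole passage from $k(k+1)$ to $p_{k,\alpha}$.
\end{remark}

\end{document}
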